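\documentclass{article}
\usepackage{amsfonts}
\usepackage{amsmath}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{defn}[theorem]{Definition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{rem}[theorem]{Remark}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}}

\def\EE{\mathbb{E}}
\def\cC{{\cal C}}
\def\bX{{\bf X}}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\sep}{sep}

\begin{document}

\title{Cartesian products in planar sets and sublevel set estimates for mixed derivatives}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that a planar set of area $p$ contains a Cartesian product of two sets whose logarithmic capacities are at least a fixed power of $p$. This determines the exponent in the Carbery-Christ-Wright sublevel set estimate for $\partial_x^k\partial_y^\ell$ within a factor $5/4$, for all $k$ and $\ell$. For $\partial_x^4\partial_y^4$ and $\partial_x^3\partial_y^5$ we find the exact exponent, which is $1/8$.
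\end{abstract}

\section{Introduction}

Let $1\le k\le\ell$ be integers and let $f$ be a real function of class $C^{k+\ell}$ on $Q=[0,1]^2$ such that
\begin{equation}\label{hyp}
\partial_x^k\partial_y^\ell f\ge1\quad\hbox{on }Q\,.
\end{equation}
Set $E_\varepsilon=\{|f|\le\varepsilon\}$. Let $\delta(k,\ell)$ be the supremum of the numbers $\delta$ for which $|E_\varepsilon|\le C\varepsilon^\delta$ holds for $0<\varepsilon\le1$, with $C$ independent of $f$ and $\varepsilon$. The model for such bounds is the sublevel set version of van der Corput's lemma.

\begin{lem}
If $g^{(m)}\ge1$ on an interval, then $|\{|g|\le\varepsilon\}|\le C_m\varepsilon^{1/m}$.
\end{lem}

The function $(x+y-1)^{k+\ell}/(k+\ell)!$ shows that $\delta(k,\ell)\le1/(k+\ell)$. The question of equality goes back to Carbery, Christ and Wright \cite{CCW}; see also \cite{CW}. The difficulty is that \eqref{hyp} says nothing about $f$ along any single horizontal or vertical line. In \cite{CCW} equality is proved for $k=1$, and for $2\le k\le\ell$ it is shown that
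\begin{equation}\label{old}
\delta(k,\ell)\ge\frac1{k(\ell+1)}\,.
\end{equation}
Recently Chen, Silier and Zhang \cite{CSZ} proved equality for $(k,\ell)=(2,2)$, $(2,3)$ and $(3,3)$. They point out that their key lemma fails for $(4,4)$, where \eqref{old} gives $1/20$ instead of $1/8$.

The geometry behind the problem is easiest to see when $k=\ell=1$. Then
\[
f(x_1,y_1)-f(x_0,y_1)-f(x_1,y_0)+f(x_0,y_0)\ge(x_1-x_0)(y_1-y_0)
\]
for $x_0<x_1$ and $y_0<y_1$. Hence $E_\varepsilon$ cannot contain the vertices of an axis-parallel rectangle of area larger than $4\varepsilon$. For higher orders, rectangles are replaced by grids. Following \cite{CSZ}, put $D_m(t_0,\dots,t_m)=\min_i\prod_{j\ne i}|t_i-t_j|$ and
\[
\cC_{k,\ell}(E)=\sup\big\{D_k(x)D_\ell(y):\ \{x_0,\dots,x_k\}\times\{y_0,\dots,y_\ell\}\subset E\big\}\,.
\]
One has $\cC_{k,\ell}(E_\varepsilon)\le C\varepsilon$, so it suffices to find well separated grids in an arbitrary set of area $p$. It is asked in \cite{CSZ} whether $\cC_{m,m}(E)\ge p^{2m}$ up to logarithmic factors.

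We shall prove (Theorem \ref{thm:all}) that $\delta(k,\ell)\ge1/\max\{k+\ell,\,2k+\ell/2\}$. In particular, for all $k$ and $\ell$,
\begin{equation}\label{new}
\frac4{5(k+\ell)}\le\delta(k,\ell)\le\frac1{k+\ell}\,.
\end{equation}
Thus $1/\delta(k,\ell)$ grows linearly with the order of the derivative, whereas \eqref{old} gives a quadratic bound. We also settle the case singled out in \cite{CSZ}, together with one more (Theorem \ref{thm:44}):
\begin{equation}\label{exact}
\delta(4,4)=\delta(3,5)=\frac18\,.
\end{equation}
We do not prove that $\delta(k,\ell)=1/(k+\ell)$ for every pair. Remark \ref{rem:open} describes what remains open.

The bound \eqref{old} comes from choosing all the rows of the grid first and then all the columns, as in the theorem of K\H{o}v\'ari, S\'os and Tur\'an \cite{KST}. We add rows and columns alternately, each new one being a conditionally independent copy of an old one. Such copies are a familiar tool for information inequalities \cite{ZY} and for Sidorenko's conjecture \cite{Sz}. Our main observation is that a copy which lands close to its original carries little new information about the other coordinate. A loss of separation at one step is therefore recovered at the later steps.

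In Section \ref{sec:cap} we carry out this construction infinitely many times and obtain a product of two Cantor sets of large capacity. The estimate \eqref{new} is deduced in Section \ref{sec:all}. Section \ref{sec:reg} develops a calculus of entropies that allows us to copy one point at a time. In Section \ref{sec:44} we use it to prove \eqref{exact}.

\section{Cartesian products of large capacity}\label{sec:cap}

In this section logarithms are to base $2$ and $C$ denotes absolute constants. We write $H$, $h$ and $I$ for Shannon entropy, differential entropy and mutual information, and we put $\Lambda(p)=2+\log(1/p)$.

\begin{defn}
A configuration of size $(a,b)$ in $E\subset Q$ consists of random vectors $X=(X_1,\dots,X_a)$ and $Y=(Y_1,\dots,Y_b)$ and a discrete random variable $W$, with the following properties. Almost surely $(X_i,Y_j)\in E$ for all $i,j$. The variable $W$ determines dyadic intervals $I_i\ni X_i$ and $J_j\ni Y_j$. The quantities $H(W)$, $h(X,Y)$, $\EE\log|I_i|$ and $\EE\log|J_j|$ are finite. The deficits of the configuration are the nonnegative numbers
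\[
\alpha=\EE\sum_i\log|I_i|-h(X\mid Y,W)\,,\qquad
\beta=\EE\sum_j\log|J_j|-h(Y\mid X,W)\,.
\]
\end{defn}

We begin with the lemma that doubles one side of a configuration.

\begin{lem}\label{lem:split}
Consider a configuration of size $(a,b)$ with deficits $(\alpha,\beta)$, and put $\rho=2a\log\big(e(5+2\alpha/a)\big)+9a$. On an extension of the probability space there is a configuration of size $(2a,b)$ with the same $Y$ and $J_j$, in which each $I_i$ is replaced by two subintervals of length $2^{-s_i}|I_i|$, $s_i\ge3$, whose distance is at least their length. Its deficits $(\alpha',\beta')$ satisfy
\begin{equation}\label{split}
\alpha'\le2\alpha^*,\qquad\beta'\le\beta+\min(\alpha^*,\beta)\,,\qquad\hbox{where }\ \alpha^*=\alpha-\EE\sum_is_i+\rho\,.
\end{equation}
In particular $\alpha^*\ge0$.
\end{lem}

\begin{proof}
Let $X'$ be a random vector which, given $(Y,W)$, is independent of $X$ and has the same law. Then $X_i'\in I_i$ and $(X_i',Y_j)\in E$. Define integers $U_i\ge0$ by
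\[
2^{-U_i-1}|I_i|<|X_i-X_i'|\le2^{-U_i}|I_i|\,,
\]
and put $s_i=U_i+3$. Let $K_i\ni X_i$ and $K_i'\ni X_i'$ be the dyadic intervals of length $2^{-s_i}|I_i|$, and let $V$ be the list of all these intervals. The new configuration is $((X,X'),Y,(W,V))$. Its intervals are separated as required.

Since $\int_0^1|s-t|^{-1/2}dt\le4$, Gibbs' inequality gives
\[
h(X_i\mid Y,W)\le h(X_i'\mid X_i,W)\le\EE\log|I_i|+2-\tfrac12\EE U_i\,.
\]
Summing over $i$, we get $\sum_i\EE U_i\le2\alpha+4a$. From $H(U_i)\le\log(e(1+\EE U_i))$ and concavity it follows that $2\sum_iH(U_i)+9a\le\rho$.

We claim that
\begin{equation}\label{HV}
H(V\mid X,W)\le\rho\,,\qquad H(V\mid Y,W)\le\rho\,.
\end{equation}
For a dyadic interval $K$, let $K^*$ be the union of $K$ and the eight intervals of the same length on each side. Then $K_i'\subset K_i^*$. So $X_i$, $U_i$ and $W$ leave at most $17$ possibilities for $(K_i,K_i')$, and the first bound follows. For the second, let $\pi$ be the law of $U_i$ and let $\nu$ be the law of $X_i$ given $(Y,W)$. The weights $\pi(u)\nu(K^*)/17^2$ on the possible values $(u,K,K')$ of $(U_i,K_i,K_i')$ have sum at most one. Hence
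\[
H(K_i,K_i'\mid Y,W)\le H(U_i)+9+\EE\log\frac1{\nu(K_i^*)}\,.
\]
Given $(Y,W)$, the event $\{U_i=u,\,K_i=K\}$ has probability at most $\nu(K)\nu(K^*)$. Therefore $\EE[\pi(U_i)/\nu(K_i^*)]\le1$, and by Jensen's inequality the last term above is at most $H(U_i)$. This proves \eqref{HV}.

Now $h(X,X'\mid Y,W,V)=2h(X\mid Y,W)-H(V\mid Y,W)$, which gives $\alpha'\le2\alpha^*$. Since $V$ is a function of $(X,X',W)$, we have $\beta'=\beta+I(Y;X'\mid X,W)$. On the one hand, conditional independence gives
\[
I(Y;X'\mid X,W)\le I(Y;X'\mid W)=I(Y;X\mid W)\le\beta\,.
\]
On the other hand, by \eqref{HV},
\begin{align*}
I(Y;X'\mid X,W)&=h(X'\mid X,W)-h(X\mid Y,W)\\
&\le H(V\mid X,W)+\EE\sum_i\log|K_i'|-h(X\mid Y,W)\le\alpha^*.
\end{align*}
The lemma follows.
\end{proof}

Recall that the logarithmic capacity of a compact set $A$ is $\capa A=\sup_\nu2^{-{\cal E}(\nu)}$, where $\nu$ runs over the probability measures on $A$ and ${\cal E}(\nu)=\iint\log\frac1{|s-t|}\,d\nu(s)d\nu(t)$.

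\begin{theorem}\label{thm:cap}
Let $E\subset Q$ be a compact set of area $p>0$. Let $k,\ell$ be positive numbers and put $N=\max\{k+\ell,\,2k+\ell/2\}$. Then there are compact sets $A,B$ such that $A\times B\subset E$ and
\[
(\capa A)^k(\capa B)^\ell\ge p^N\Lambda(p)^{-C(k+\ell)}\,.
\]
\end{theorem}

\begin{proof}
We start from a uniformly distributed point of $E$, with $I_1=J_1=[0,1)$. This is a configuration of size $(1,1)$ whose deficits are at most $\log(1/p)$. In round $n=0,1,\dots$ we apply Lemma \ref{lem:split} first to the $Y$ side and then to the $X$ side. The size passes from $(2^n,2^n)$ to $(2^{n+1},2^{n+1})$. Each application multiplies $\alpha+\beta+a+b$ by at most an absolute constant. Hence both error terms $\rho$ in round $n$ are at most
\[
\rho_n=C2^n(n+\log\Lambda(p))\,.
\]

Let $(\alpha,\beta)$ be the deficits at the start of round $n$. Let $T_n$ and $S_n$ be the values of $\EE\sum_is_i$ for the $Y$ side and the $X$ side. By \eqref{split} there are $\alpha^*,\beta^*\ge0$ such that, with $\mu=\min(\alpha,\beta^*)$ and $m=\min(\alpha^*,2\beta^*)$,
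\[
T_n\le\beta-\beta^*+\rho_n\,,\qquad S_n\le\alpha+\mu-\alpha^*+\rho_n\,,
\]
and the deficits at the end of the round are at most $2\alpha^*$ and $2\beta^*+m$. Put
\[
\gamma=(k-\ell/2)^+,\qquad\Psi_n=k\alpha+\ell\beta+\gamma\min(\alpha,\beta)\,.
\]
Since $\min(2\alpha^*,2\beta^*+m)=2m$, we have $\Psi_{n+1}\le2k\alpha^*+2\ell\beta^*+(\ell+2\gamma)m$. Using $(k-\gamma)\mu\le(k-\gamma)\beta^*$, we obtain
\begin{multline*}
kS_n+\ell T_n+\tfrac14\Psi_{n+1}\le k\alpha+\ell\beta+\gamma\mu+(k+\ell)\rho_n\\
+\Big[\frac{\ell+2\gamma}4\,m-\frac k2\,\alpha^*-\Big(\frac\ell2-k+\gamma\Big)\beta^*\Big]\,.
\end{multline*}
The bracket is nonpositive, because $\alpha^*\ge m$, $\beta^*\ge m/2$ and $\ell/2-k+\gamma\ge0$. Also $\mu\le\min(\alpha,\beta)+\rho_n$. Thus
\[
kS_n+\ell T_n+\tfrac14\Psi_{n+1}\le\Psi_n+2(k+\ell)\rho_n\,.
\]
Multiply by $4^{-n}$ and sum. Since $k+\ell+\gamma=N$, this yields
\begin{equation}\label{sum}
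\sum_{n\ge0}4^{-n}(kS_n+\ell T_n)\le N\log\frac1p+C(k+\ell)\log\Lambda(p)\,.
\end{equation}

The closures of the intervals $I_i$ define a random Cantor set $A$, with $2^n$ intervals in generation $n$. Similarly the $J_j$ define a set $B$. Every point of $A\times B$ is a limit of points $(X_i,Y_j)\in E$, so $A\times B\subset E$ almost surely. Let $\nu_A$ give mass $2^{-n}$ to each interval of generation $n$, and define $\nu_B$ in the same way. For distinct $s,t\in A$, the number $\log(1/|s-t|)$ is at most the sum of the $s_i$ over the intervals, of all generations, which contain both points. An interval of generation $n$ contains both with $\nu_A\otimes\nu_A$ probability $4^{-n}$. Therefore
\[
\EE\,{\cal E}(\nu_A)\le\sum_n4^{-n}S_n\,,\qquad\EE\,{\cal E}(\nu_B)\le\sum_n4^{-n}T_n\,.
\]
For some outcome, $k{\cal E}(\nu_A)+\ell{\cal E}(\nu_B)$ is at most the right side of \eqref{sum}. This proves the theorem.
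\end{proof}

\begin{rem}
Eggleston \cite{Eg} showed that a planar set of positive measure contains the product of a perfect set and a set of positive measure. That theorem gives no lower bound for the size of the first factor. Theorem \ref{thm:cap} makes both factors nonpolar. The strip $|x-y|\le p$ shows that $N$ cannot be replaced by a number smaller than $k+\ell$.
\end{rem}

\section{Sublevel set estimates for all orders}\label{sec:all}

We first recall from \cite{CCW,CSZ} how grids control sublevel sets. If $f$ satisfies \eqref{hyp}, the mean value theorem for divided differences, applied in each variable, gives
\[
\sum_{i=0}^k\sum_{j=0}^\ell\frac{f(x_i,y_j)}{\prod_{r\ne i}(x_i-x_r)\prod_{s\ne j}(y_j-y_s)}\ge\frac1{k!\,\ell!}\,.
\]
For a grid in $E_\varepsilon$, each term has modulus at most $\varepsilon/(D_k(x)D_\ell(y))$. Hence
\begin{equation}\label{grid}
\cC_{k,\ell}(E_\varepsilon)\le(k+1)!\,(\ell+1)!\,\varepsilon\,.
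\end{equation}

\begin{theorem}\label{thm:all}
Let $1\le k\le\ell$ be integers and put $N=\max\{k+\ell,\,2k+\ell/2\}$. Every measurable set $E\subset Q$ of area $p>0$ satisfies
\[
\cC_{k,\ell}(E)\ge p^N\Lambda(p)^{-C(k+\ell)}\,.
\]
If $f$ satisfies \eqref{hyp}, then $|E_\varepsilon|\le C_{k,\ell}\,\varepsilon^{1/N}\Lambda(\varepsilon)^C$ for $0<\varepsilon\le1$. Here $C$ is an absolute constant.
\end{theorem}

\begin{proof}
Apply Theorem \ref{thm:cap} to a compact subset of $E$ of area at least $p/2$. Choose $x_0,\dots,x_k\in A$ maximizing $\prod_{i<j}|x_i-x_j|$. For each $i$, the modulus of the monic polynomial $\prod_{j\ne i}(t-x_j)$ attains its maximum on $A$ at $x_i$. A monic polynomial of degree $k$ has maximum modulus at least $(\capa A)^k$ on $A$ (see \cite[Theorem 5.5.4]{Ra}). Hence $D_k(x)\ge(\capa A)^k$. The same argument applies to $B$, and the first assertion follows.

The second assertion is trivial if $p=|E_\varepsilon|\le\varepsilon$. Otherwise $\Lambda(p)\le\Lambda(\varepsilon)$, and it follows from the first one and \eqref{grid}.
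\end{proof}

Since $N\le\frac54(k+\ell)$ when $k\le\ell$, we have proved \eqref{new}.

\section{Regular families of random variables}\label{sec:reg}

To obtain \eqref{exact} we must control the separation of every point of the grid, and averages are no longer sufficient. We pass to a limit in which all densities are essentially constant. The resulting entropies are similar to the coarse dimensions of Hrushovski \cite{Hr}.

Let $R$ tend to infinity along a sequence of integers. All random variables depend on $R$, and we pass to subsequences freely. A \emph{node} is a random variable $X$ with values in $[0,1)$. Its \emph{cell} $X^{[n]}$ of depth $n\ge0$ is the $R$-adic interval of length $R^{-n}$ that contains it. For a finite collection $S$ of nodes and cells, let $\varphi_S$ be their joint density evaluated at $S$. We use Lebesgue measure for nodes and counting measure for cells.

\begin{defn}
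A finite family of nodes with a joint density is regular if, for every finite collection $S$ of its nodes and their cells, $-\log_R\varphi_S$ converges in probability to a constant $H(S)$.
\end{defn}

From now on $H$ has this meaning. Conditional entropy and mutual information are defined from it by the usual formulas, and $d(X\mid T)=-H(X\mid T)$. Markov's inequality, applied to ratios of densities, shows that conditional mutual information is nonnegative and that
\[
H(X^{[n]}\mid T)\ge0\,,\qquad H(X\mid X^{[n]})\le-n\,.
\]
Thus the usual rules for entropy are available. We shall often use the following two, which come from expanding $I(A;B,C\mid T)$ in two ways:
\begin{align}
I(A;B\mid C,T)=0\ &\Longrightarrow\ I(A;C\mid B,T)\le I(A;C\mid T)\,,\label{M1}\\
I(A;B\mid T)=0\ &\Longrightarrow\ I(A;C\mid B,T)\ge I(A;C\mid T)\,.\label{M2}
\end{align}
If $H(X^{[n]}\mid T)=0$, then $n\le d(X\mid T)$. We denote the largest such $n$ by $n(X\mid T)$.

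\begin{lem}\label{lem:reg}
Suppose that a finite family of nodes has a joint density $\varphi$ and that $\log_R\varphi$ is tight. Then the family becomes regular after conditioning on suitable events $G_R$. These can be chosen inside any given events of probability tending to one. Every linear identity between the variables $-\log_R\varphi_S$ which holds in the limit in probability before the conditioning holds for the numbers $H(S)$.
\end{lem}

\begin{proof}
Each $\log_R\varphi_S$ is tight from below, because the reference measure has total mass at most a fixed power of $R$. It is tight from above, because $\varphi/\varphi_S$ is a conditional density on a unit cube and so exceeds $1/R$ with probability tending to one. Hence, along a subsequence, the countable vector $\Phi_R=(-\log_R\varphi_S)_S$ converges in law for the product topology. Choose a point $(H(S))_S$ in the support of the limit. It satisfies the identities in question.

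Let $G_R$ be the intersection of the given event with the event that $\Phi_R$ lies in a neighborhood of this point. We let the neighborhoods shrink so slowly that $P(G_R)=R^{-o(1)}$. Conditioning on $G_R$ multiplies $\varphi_S$ by $P(G_R\mid S)/P(G_R)$. This factor is at most $R^{o(1)}$. For each $\tau>0$, it is less than $R^{-\tau}$ with conditional probability at most $R^{-\tau}$. So the new variables $-\log_R\varphi_S$ converge in probability to $H(S)$.
\end{proof}

For two nodes we write $\sep(X,X_0)=-\log_R|X-X_0|$.

\begin{lem}\label{lem:copy}
Let $X$ be a node of a regular family, let $T$ be a collection of other nodes and of cells, and let $n=n(X\mid T)$. The family can be enlarged to a regular family, without changing the old entropies, by a node $X'$ with the following properties. We call $X'$ a copy of $X$ over $T$.
\begin{description}
\item{(i)} We have $X'^{[n]}=X^{[n]}$. The collections $(X',T)$ and $(X,T)$ have the same entropies, cells included. The mutual information of $X'$ and the remaining old nodes, given $T$, is zero.
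\item{(ii)} Any Borel relation satisfied almost surely by $(X,T)$ is satisfied by $(X',T)$.
\item{(iii)} Almost surely, $\sep(X',X_0)\le n+1$ for every old node $X_0$, and $\sep(X',X_0)\le\sep(X,X_0)+2$ if $X_0\ne X$.
\item{(iv)} If $T=(Y,T_0)$ and $U$ is a collection of old variables that contains $X$ and $T_0$ but not the node $Y$, then
\[
d(Y\mid U,X')-d(Y\mid U)=I(Y;X'\mid U)\le I(Y;X\mid T_0,X^{[n]})\,.
\]
\end{description}
\end{lem}

\begin{proof}
Draw $X'$ from the law of $X$ given $(T,X^{[n]})$, conditionally independently of all old variables. By the maximality of $n$, the conditional probability of the cell $X'^{[n+1]}$ is at most $R^{-c}$, for some $c>0$, with probability tending to one. If $|X'-X_0|<R^{-n-1}$, this cell is one of three cells determined by $X_0$. So the first bound in (iii) holds with probability tending to one. We apply Lemma \ref{lem:reg} inside this event. Then (ii) is clear, and (i) holds because $H(X^{[n]}\mid T)=0$.

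If $|X-X_0|\ge2R^{-n}$, then $|X'-X_0|\ge|X-X_0|/2$. Otherwise $n+1\le\sep(X,X_0)+2$. This gives the second bound in (iii). Finally, (iv) follows from (i) and \eqref{M1}.
\end{proof}

\section{The derivatives $\partial_x^3\partial_y^5$ and $\partial_x^4\partial_y^4$}\label{sec:44}

In the case $(4,4)$ the last two columns of the grid can be chosen in three ways. The following elementary lemma will show that one of them is always good.

\begin{lem}\label{lem:num}
Let $t,g,v,\theta,\lambda_1,\lambda_2,\lambda_3$ be nonnegative. Let $g-t\le z_i\le\lambda_i$ for $i=1,2,3$, with $z_1\le z_2$. Suppose that $\sigma=3t-g-\lambda_1-\lambda_2-\lambda_3\ge v$ and that one of the following holds:
\begin{description}
\item{(A)} $\theta\le3g-t$, and $\lambda_i\le t-g$ for all $i$;
\item{(B)} $\theta=0$ and $\sigma\ge3g-t$.
\end{description}
Put
\[
a_{13}=2t+2\max(z_1+g,z_3)\,,\quad a_{12}=2t+2z_2+4g\,,\quad a_{33}=4t+4z_3\,,
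\]
\[
b_{ij}=3t-g+\lambda_i+\lambda_j+\max\big(v-z_i^+-z_j^+,\ \theta-z_i-z_j\big)\,.
\]
Then $a_{ij}+b_{ij}\le8t$ for at least one of the pairs $ij=13,\,12,\,33$.
\end{lem}

\begin{proof}
In case (A) we take the pair $13$. If the maximum in $b_{13}$ is the first term, then $v\le\sigma$ gives
\[
a_{13}+b_{13}\le8t+\max(z_1^+-\lambda_2,\ z_3^+-2g)\le8t\,,
\]
because $z_1^+\le z_2^+\le\lambda_2$ and $z_3^+\le t-g\le2g$. If it is the second term, then $|z_i|\le t-g$ gives
\[
a_{13}+b_{13}=5t+\theta+\lambda_1+\lambda_3+|z_1+g-z_3|\le5t+(3g-t)+4(t-g)+g=8t\,.
\]

In case (B) put $\zeta_i=\min(z_i^+,z_i+\sigma/2)$. Then $z_i\le\zeta_i\le\lambda_i$, $\zeta_1\le\zeta_2$ and $b_{ij}\le3t-g+\sigma+\lambda_i+\lambda_j-\zeta_i-\zeta_j$. Hence
\begin{align*}
a_{13}+b_{13}&\le8t-\lambda_2+\max(\zeta_1-\zeta_3,\ \zeta_3-\zeta_1-2g)\,,\\
a_{12}+b_{12}&\le8t+2g-\lambda_3+\lambda_2-\zeta_1\,.
\end{align*}
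Suppose that both sums exceed $8t$. The second inequality gives $\zeta_3-\zeta_1-2g\le\lambda_3-\zeta_1-2g<\lambda_2$. The first one then gives $\zeta_3<\zeta_1-\lambda_2\le0$. Returning to the second, we find $\lambda_3+\zeta_3<2g$. Since $\zeta_3<0$, we have $z_3=\zeta_3-\sigma/2$, and so
\[
a_{33}+b_{33}\le7t-g-\sigma+2(\lambda_3+\zeta_3)<7t+3g-\sigma\le8t\,.
\]
\end{proof}

\begin{theorem}\label{thm:44}
Let $(k,\ell)=(3,5)$ or $(4,4)$. For every $\eta>0$ there is $c>0$ such that $\cC_{k,\ell}(E)\ge c\,|E|^{8+\eta}$ for all measurable $E\subset Q$. Consequently $\delta(3,5)=\delta(4,4)=1/8$.
\end{theorem}

\begin{proof}
The second assertion follows from the first one and \eqref{grid}. Fix an integer $L\ge1$ and Borel sets $E_R\subset Q$ with $|E_R|\ge R^{-L}$. We shall show that, along a subsequence,
\begin{equation}\label{goal}
\cC_{k,\ell}(E_R)\ge R^{-8L-C_0}
\end{equation}
with an absolute constant $C_0$. This is enough. Indeed, a sequence of counterexamples would have areas $p\to0$ by Theorem \ref{thm:all}, and \eqref{goal} with $R=\lceil p^{-1/L}\rceil$ and $L>C_0/\eta$ would give a contradiction.

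Take a uniformly distributed point of $E_R$ and apply Lemma \ref{lem:reg}. We obtain a regular pair $(X,Y)\in E_R$ with $d(X\mid Y)\le L$ and $d(Y\mid X)\le L$. Each new column will be a copy over a collection containing all the current rows, and vice versa. By Lemma \ref{lem:copy}(ii) the grid stays in $E_R$. For the final columns $x$ and rows $y$ put $P_x=-\log_RD_k(x)$ and $P_y=-\log_RD_\ell(y)$. We need $P_x+P_y\le8L+O(1)$, where $O(1)$ is bounded by an absolute constant. All separations are estimated by Lemma \ref{lem:copy}(iii).

\medskip\noindent\emph{The case $(3,5)$.} Let $Y_1=Y$, let $Y_2$ be a copy of $Y$ over $X$, and put $v=n(Y\mid X)$. Then $I(X;Y_2\mid Y_1)\le L-v$, so $d(X\mid Y_1,Y_2)\le2L-v$. Put $u=n(X\mid Y_1,Y_2)$ and
\[
w=I(X;Y_1\mid Y_2,X^{[u]})=I(X;Y_2\mid Y_1,X^{[u]})\,.
\]
By \eqref{M1}, $2w\le I(X;Y_1,Y_2\mid X^{[u]})\le2L-v-u$. Add three copies of $X$ over $(Y_1,Y_2)$. By Lemma \ref{lem:copy}(iv), $d(Y_i\mid\hbox{the four columns})\le L+3w$. Now add two copies of each $Y_i$ over the four columns. Then
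\[
P_x+P_y\le3u+3v+2(L+3w)+O(1)\le8L+O(1)\,.
\]

\medskip\noindent\emph{The case $(4,4)$.} Put
\[
F_x=\max_n\big(n-2H(X^{[n]}\mid Y)\big)\,,\qquad F_y=\max_n\big(n-2H(Y^{[n]}\mid X)\big)\,.
\]
The maxima exist because $H(X^{[n]}\mid Y)\ge n-L$, and similarly for $Y$. After transposing the sets if necessary, we may assume $F_x\le F_y$. These numbers are entropy versions of the two fractional energies of order $1/2$ in \cite[Section 5]{CSZ}, and the idea of playing them against each other comes from there. Every pair $(X_i,Y_j)$ below has the same entropies as $(X,Y)$. In particular
\begin{equation}\label{frost}
n\le F_x+2H(X_i^{[n]}\mid Y_1)\qquad\hbox{for all }n\,.
\end{equation}

\emph{Step 1: two columns.} Let $X_1=X$, $Y_1=Y$, and let $X_3$ be a copy of $X_1$ over $Y_1$. By \eqref{frost}, $\sep(X_1,X_3)\le F_x+1$. Put $\beta=d(Y\mid X_1,X_3)$. For every $n$, \eqref{M1} gives $I(Y;X_1,X_3\mid Y^{[n]})\le2I(Y;X\mid Y^{[n]})$. Therefore
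\[
\beta\le d(Y\mid X_1,X_3,Y^{[n]})\le2d(Y\mid X,Y^{[n]})-n\le2L+2H(Y^{[n]}\mid X)-n\,.
\]
Choosing the best $n$, we get
\begin{equation}\label{beta}
\beta+F_x\le\beta+F_y\le2L\,.
\end{equation}

\emph{Step 2: two rows.} Let $Y_3$ be a copy of $Y_1$ over $(X_1,X_3)$. Put
\[
v_0=n(Y_1\mid X_1,X_3)\,,\qquad Z=Y_1^{[v_0]}=Y_3^{[v_0]}\,,\qquad t=(\beta-v_0)/2\,,
\]
and $\kappa_i=I(X_i;Y_3\mid Y_1)=I(X_i;Y_1\mid Y_3)$. By \eqref{M2} and Lemma \ref{lem:copy}(iv), $\kappa_1\le I(X_1;Y_1\mid X_3,Z)$. By \eqref{M1}, this is at most $I(X_1;Y_1\mid Z)=I(X_3;Y_1\mid Z)$. Hence
\[
2\kappa_1\le I(X_1;Y_1\mid X_3,Z)+I(X_3;Y_1\mid Z)=I(X_1,X_3;Y_1\mid Z)\le2t\,.
\]
Thus $\kappa_1\le t$, and likewise $\kappa_3\le t$. Since $I(X_1;X_3\mid Y_3)=0$, \eqref{M2} also gives
\begin{equation}\label{dY}
\beta=d(Y_1\mid X_1,X_3,Y_3)\ge d(Y_1\mid Y_3)+\kappa_1+\kappa_3\,.
\end{equation}
The same holds with $Y_1$ and $Y_3$ exchanged.

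\emph{Step 3: three columns.} For $i=1,3$ let $Z_i$ be the cell of $X_i$ of depth $n(X_i\mid Y_1,Y_3)$, and put $g_i=H(Z_i\mid Y_1)=H(Z_i\mid Y_3)$. Relabel the columns so that $g:=g_1\le g_3$. The chain rule gives
\begin{equation}\label{w}
I(X_i;Y_1\mid Y_3,Z_i)=I(X_i;Y_3\mid Y_1,Z_i)=\kappa_i-g_i\le t-g\,.
\end{equation}
Replace $X_3$ by a copy of itself over $(Y_1,Y_3)$, and discard the old node. By \eqref{M1} and \eqref{dY}, we still have $d(Y_1\mid X_1,X_3,Y_3)\le\beta$. Next let $X_2$ be a copy of $X_1$ over $(Y_1,Y_3)$, and put $Z_2=Z_1$, $g_2=g$, $\kappa_2=\kappa_1$ and $\bX=(X_1,X_2,X_3)$. Given $(Y_1,Y_3)$, each of the three columns has zero mutual information with the other two. By \eqref{frost},
\[
\sep(X_1,X_2)\le F_x+2g+1\,,\qquad\sep(X_i,X_3)\le F_x+O(1)\quad(i=1,2)\,.
\]
By Lemma \ref{lem:copy}(iv) and \eqref{w},
\begin{equation}\label{three}
d(Y_1\mid\bX,Y_3)\le v_0+3t-g\,,\qquad d(Y_3\mid\bX,Y_1)\le v_0+3t-g\,.
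\end{equation}

\emph{Step 4: three rows.} Put $\omega=I(Y_1;Y_3\mid\bX,Z)$. We distinguish two cases.
\begin{description}
\item{(A)} If $\omega\le3g-t$, put $T=(\bX,Y_3)$ and $\theta=\omega$.
\item{(B)} If $\omega>3g-t$, put $T=(\bX,Z)$ and $\theta=0$.
\end{description}
Let $Y_2$ be a copy of $Y_1$ over $T$. Put $v=n(Y_1\mid T)-v_0\ge0$ and $\lambda_i=I(X_i;Y_2\mid Y_1,Y_3)$. By \eqref{three},
\begin{equation}\label{four}
\begin{aligned}
d(Y_2\mid\bX,Y_1,Y_3)&=d(Y_1\mid T)\le v_0+3t-g\,,\\
d(Y_3\mid\bX,Y_1,Y_2)&\le v_0+3t-g+\theta\,.
\end{aligned}
\end{equation}
The second line follows from Lemma \ref{lem:copy}(iv) in case (A) and from Lemma \ref{lem:copy}(i) in case (B). In case (B) the bound in the first line improves by $\omega$. Since $Y_1$ and $Y_2$ share a cell of depth $v_0+v$, \eqref{M2} gives
\[
\lambda_1+\lambda_2+\lambda_3\le I(\bX;Y_2\mid Y_1,Y_3)\le d(Y_1\mid T)-v_0-v\,.
\]
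So $\sigma=3t-g-\lambda_1-\lambda_2-\lambda_3\ge v$, and in case (B) also $\sigma\ge\omega>3g-t$.

In case (A), let $\bX_{-i}$ denote the two columns other than $X_i$. Recall that $H(Z_i\mid Y_1,Y_3)=0$. Using \eqref{M2}, then \eqref{M1} twice, and finally \eqref{w}, we get
\begin{align*}
\lambda_i&\le I(X_i;Y_2\mid\bX_{-i},Y_1,Y_3,Z_i)\le I(X_i;Y_2\mid\bX_{-i},Y_3,Z_i)\\
&=I(X_i;Y_1\mid\bX_{-i},Y_3,Z_i)\le I(X_i;Y_1\mid Y_3,Z_i)\le t-g\,.
\end{align*}

\emph{Step 5: completing the grid.} Let $Z_i'$ be the cell of $X_i$ of depth $n_i=n(X_i\mid Y_1,Y_2,Y_3)$, and put $z_i=H(Z_i'\mid Y_1)-t$. Then $z_i\ge g-t$, and $n_i\le F_x+2(t+z_i)$ by \eqref{frost}. Moreover
\begin{equation}\label{rest}
0\le I(X_i;Y_2,Y_3\mid Y_1,Z_i')=\kappa_i+\lambda_i-(t+z_i)\le\lambda_i-z_i\,.
\end{equation}
Exchanging $X_1$ and $X_2$ if necessary, assume $z_1\le z_2$. All the hypotheses of Lemma \ref{lem:num} hold. Let $ij$ be the pair it provides. Add a copy of $X_i$ and a copy of $X_j$ over $(Y_1,Y_2,Y_3)$.

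For each of the five columns we add up its separations from the other four. Apart from $4F_x+O(1)$, the sums are bounded as follows.
\begin{itemize}
\item If $ij=13$: by $2(t+z_1)+2g$ for $X_1$ and its copy, by $4g$ for $X_2$, and by $2(t+z_3)$ for $X_3$ and its copy.
\item If $ij=12$: by $2(t+z_2)+4g$ for $X_1$, $X_2$ and their copies, and by $0$ for $X_3$.
\item If $ij=33$: by $4(t+z_3)$ for $X_3$ and its copies, and by $2g$ for $X_1$ and $X_2$.
\end{itemize}
Since $t+z_r\ge g$ for each $r$, we have $P_x\le4F_x+a_{ij}+O(1)$ in all three cases.

By Lemma \ref{lem:copy}(iv) and \eqref{rest}, a copy of $X_r$ increases $d(Y_3\mid\hbox{all other nodes})$ by at most $\lambda_r-z_r$. It increases $d(Y_2\mid\hbox{all other nodes})$ by at most
\[
I(X_r;Y_2\mid Y_1,Y_3,Z_r')\le\min(\lambda_r,\lambda_r-z_r)=\lambda_r-z_r^+\,.
\]
Finally add a copy of $Y_2$ and a copy of $Y_3$ over the five columns. We use \eqref{four} and the bound $n(\cdot\mid\cdot)\le d(\cdot\mid\cdot)$. Apart from $4v_0+O(1)$, the sum of the separations of a row from the other four is at most
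\[
\begin{array}{ll}
v+3t-g+\lambda_i+\lambda_j-z_i^+-z_j^+&\hbox{for $Y_2$ and its copy,}\\
\theta+3t-g+\lambda_i+\lambda_j-z_i-z_j&\hbox{for $Y_3$ and its copy,}\\
2v\le v+3t-g&\hbox{for $Y_1$.}
\end{array}
\]
Hence $P_y\le4v_0+b_{ij}+O(1)$. Lemma \ref{lem:num} and \eqref{beta} now give
\[
P_x+P_y\le4F_x+4v_0+8t+O(1)=4(F_x+\beta)+O(1)\le8L+O(1)\,.
\]
This proves \eqref{goal}.
\end{proof}

\begin{rem}\label{rem:open}
Theorem \ref{thm:44} gives the power predicted in \cite{CSZ} for $m=4$, with an arbitrarily small power loss in place of a logarithmic one. For $m\ge5$ we obtain only
\[
\frac2{5m}\le\delta(m,m)\le\frac1{2m}\,.
\]
More generally, a gap remains for the pairs with $k\le\ell<2k$ other than those in \eqref{exact} and in \cite{CCW,CSZ}. The question of \cite{CSZ} would be answered for every $m$ if Theorem \ref{thm:cap} held with $N=2$ for $k=\ell=1$. We do not know whether this is true.
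\end{rem}

\begin{thebibliography}{9}
\bibitem{CCW} Carbery, A.; Christ, M. and Wright, J. Multidimensional van der Corput and sublevel set estimates. J. Amer. Math. Soc. 12 (1999), no. 4, 981-1015.
\bibitem{CW} Carbery, A. and Wright, J. What is van der Corput's lemma in higher dimensions? Publ. Mat., Extra volume (2002), 13-26.
\bibitem{CSZ} Chen, Y.; Silier, O. and Zhang, R. Cartesian grids and planar sublevel sets for mixed derivatives. arXiv:2612.39624 (2026).
\bibitem{Eg} Eggleston, H. G. Two measure properties of Cartesian product sets. Quart. J. Math. Oxford Ser. (2) 5 (1954), 108-115.
\bibitem{Hr} Hrushovski, E. On pseudo-finite dimensions. Notre Dame J. Form. Log. 54 (2013), 463-495.
\bibitem{KST} K\H{o}v\'ari, T.; S\'os, V. T. and Tur\'an, P. On a problem of K. Zarankiewicz. Colloq. Math. 3 (1954), 50-57.
\bibitem{Ra} Ransford, T. Potential theory in the complex plane. Cambridge University Press, Cambridge, 1995.
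\bibitem{Sz} Szegedy, B. An information theoretic approach to Sidorenko's conjecture. arXiv:1406.6738 (2014).
\bibitem{ZY} Zhang, Z. and Yeung, R. W. On characterization of entropy function via information inequalities. IEEE Trans. Inform. Theory 44 (1998), no. 4, 1440-1452.
\end{thebibliography}
\end{document}
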